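\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\AAA}{\mathbb A^1}
\newcommand{\GGG}{\mathbb G_m}
\newcommand{\FFF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathfrak p}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\begin{document}
\title{Factors of $f(X)-g(Y)$ of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The quadratic factors of $f(X)-g(Y)$ were determined by Bilu \cite{Bilu} in
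characteristic $0$, and by Kulkarni, M\"uller and Sury \cite{KMS} in every
characteristic. Here we treat factors of any degree $d$ over any field. In
characteristic $0$, Behajaina, K\"onig and Neftin \cite{BKN} have recently
decided when $f(X)-g(Y)$ is reducible. They point out that little is known in
positive characteristic beyond \cite{KMS}. Monodromy groups of indecomposable
polynomials in that setting are studied in \cite{GS,GZ}.

We show that the Dickson and additive families which occur for $d=2$ account
for all factors, up to inner polynomials of degree about $d^3$. Let $D_n$ be
the Dickson polynomial defined by $D_n(z+1/z)=z^n+1/z^n$. The counterpart of
\cite[Theorems 1.1 and 1.2]{KMS} is

\begin{Theorem}\label{T:main}
  There is an absolute constant $c$ with the following property. Let $K$ be a
  field of characteristic $p\ge0$, let $f,g\in K[X]$ be nonconstant, and let
  $q(X,Y)$ be an irreducible factor of $f(X)-g(Y)$ of degree $d$. Then there
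  are $\Phi,f_1,g_1,u,v\in K[X]$ with
  \[
  f=\Phi\circ f_1\circ u,\qquad g=\Phi\circ g_1\circ v,\qquad
  \deg u,\deg v\le c\,d^3(1+\log d)^c,
  \]
  such that $q(X,Y)$ divides $f_1(u(X))-g_1(v(Y))$. Moreover, for suitable
  linear $\lambda,\mu,\nu\in\bar K[X]$, the polynomials $f_2=\lambda\circ
  f_1\circ\mu$ and $g_2=\lambda\circ g_1\circ\nu$ satisfy one of the
  following:
  \begin{itemize}
  \item[(a)] $f_2=D_n$ and $g_2=\pm D_m$, where $p\nmid nm$.
  \item[(b)] $f_2(X^r)=L_1(X)^h$ and $g_2(X^s)=L_2(X)^h$, where $p\nmid h$,
    the integers $r$ and $s$ divide $h$, and $L_1,L_2\in\bar K[X]$ are
    separable additive polynomials.
  \end{itemize}
\end{Theorem}

Case (b) includes $f_1=g_1=X$, and for $p=0$ it consists of power maps. No
separability hypothesis on $f$ or $g$ is needed. The exponent $3$ is best
possible in every positive characteristic:

\begin{Theorem}\label{T:sharp}
  Let $r\ge7$ be a power of $p$, let $K\supseteq\FFF_{r^2}$, and choose
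  nonzero $a,b\in\FFF_{r^2}$ with $a^{r+1}+b^{r+1}=1$. Set
  $f=g=h(X^{r+1})$, where
  \[
  h(X)=X(1-X)(1+X+\dots+X^{r-2})^{r+1}.
  \]
  Then $q(X,Y)=(Y-aX)^{r+1}+b^{r+1}(X^{r+1}-1)$ is an irreducible factor of
  $f(X)-g(Y)$ of degree $d=r+1$. Every decomposition of type (a) or (b) such
  that $q$ divides $f_1(u(X))-g_1(v(Y))$ has $\deg u=\deg v=d(d-1)(d-2)$.
\end{Theorem}

\begin{Remark}
  The quadratic examples in \cite{KMS} show that $\deg f_1$ cannot be bounded
  in terms of $d$, in either case of Theorem \ref{T:main}. We do not compute
  $c$, so for $d\le2$ the lists in \cite{KMS} remain more precise.

  An exact list for $d=3$ would contain large sporadic pairs. For $p=23$, let
  $\PSL_2(23)$ act on the projective line. It has a dihedral subgroup of order
  $24$ and a subgroup $\Sym_4$ which share a Sylow $2$-subgroup. Both act
  regularly on $\mathbb P^1(\FFF_{23})$, so the quotients are given by
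  polynomials $f,g$ of degree $253$ (compare \cite[Table A]{GZ}), and
  $f(X)-g(Y)$ has a cubic factor.
\end{Remark}

For $d=2$ the Galois group is dihedral. For $d\ge3$ there is no such
description, and we work instead with the bipartite graph which $q$ defines on
the roots of $f(X)-t$ and $g(Y)-t$. Small connected subgraphs give curves of
small genus. On the other hand, a minimal quotient of the graph which is not of
type (a) or (b) gives such a curve whose genus is not too small. Comparing the
two estimates bounds $\deg u$ and $\deg v$. The proof depends on the
classification of finite simple groups.

The graph is the usual one attached to a correspondence, see \cite{Kr}, and
the use of normal quotients follows Praeger \cite{Pr}. In characteristic $0$,
Pakovich \cite{Pa} relates components of small genus to Galois closures of
genus at most $1$. Lemma \ref{L:affine} is in the spirit of the genus
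computations in \cite{GM}. Theorem \ref{T:sharp} uses two of the known Galois
points of the Hermitian curve \cite{Ho}, and closely related polynomials occur
in \cite{GZ}.

\section{Preparation}
We write $A\ll B$ if $A\le cB$ for an absolute constant $c$. Throughout this
section $k$ is algebraically closed of characteristic $p$, and $\Omega/k(t)$ is
a finite Galois extension with group $G$. By $I$ we denote an inertia group
over $t=\infty$. It has a normal Sylow $p$-subgroup with cyclic quotient. If
$p=0$, then $p$-groups are understood to be trivial.

\begin{Definition}
  For $H\le G$ let $Z_H$ be the normalization of the affine $t$-line in
  $\Omega^H$. Let $\gamma(H)$ be its genus, and $s(H)$ its number of points at
  infinity, which is the number of orbits of $I$ on $G/H$. Set
  \[
  e(H)=2\gamma(H)-2+s(H),\qquad \eps(H)=\abs H\,e(H).
  \]
  We call $H$ \emph{flat} if $e(H)\le0$. This means that $Z_H\cong\AAA$
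  (where $e(H)=-1$) or $Z_H\cong\GGG$ (where $e(H)=0$).
\end{Definition}

If $H$ is not flat, then $e(H)\ge\max(1,s(H)/3)$. Finite groups acting
faithfully on $\AAA$ or $\GGG$ are solvable.

For $1\ne\sigma\in G$, let $\iota(\sigma)$ be the number of pairs $(\pt,i)$
such that $\sigma$ lies in the $i$th lower ramification group $G_{\pt,i}$ of
the place $\pt$ of $\Omega$. Here $i\ge0$ if $\pt$ is finite, and $i\ge1$ if
$\pt$ lies over $\infty$. For a subset of $G\setminus\{1\}$, we write $\iota$
for the sum over its elements.

\begin{Lemma}\label{L:iota}
  If $H\le H'\le G$, then $\eps(H)=\eps(H')+\iota(H'\setminus H)$. In
  particular $\eps(H)\ge\eps(H')$, and overgroups of flat groups are flat.
\end{Lemma}
\begin{proof}
  The Hurwitz and Hilbert formulas, and the orbit counting lemma, give
  \begin{align*}
    \abs H(2\gamma(H)-2)&=2\gamma(1)-2-\sum_\pt\sum_{i\ge0}
    (\abs{H\cap G_{\pt,i}}-1),\\
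    \abs Hs(H)&=s(1)+\sum_{\pt\mid\infty}(\abs{H\cap G_{\pt,0}}-1).
  \end{align*}
  Adding these, we get $\eps(H)=\eps(1)-\iota(H\setminus\{1\})$.
\end{proof}

\begin{Lemma}\label{L:abelian}
  Let $H'$ be flat, and let $H\trianglelefteq H'$ with $H'/H$ an elementary
  abelian $\ell$-group.
  \begin{itemize}
  \item[(a)] If $H$ is not flat, then $\eps(H)\ge\abs{H'}/4$.
  \item[(b)] Suppose that $\ell=p$ and $Z_{H'}\cong\AAA$, with coordinate $z$.
    Then $e(H)=-1$ if and only if $\Omega^H/k(z)$ is a compositum of
    extensions $\xi^p-\xi=\lambda z$ with $\lambda\in k$.
  \end{itemize}
\end{Lemma}
\begin{proof}
  Set $n=[H':H]$. For a character $\chi$ of $H'/H$, let $a(\chi)$ be the sum of
  its Artin conductors at the finite points and its Swan conductors at
  infinity. The conductor-discriminant formula gives
  $e(H)=ne(H')+\sum_\chi a(\chi)$.

  If $Z_{H'}\cong\GGG$, then the $\chi$ with $a(\chi)=0$ form a subgroup. So
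  $e(H)>0$ implies $e(H)\ge n/2$.

  Let $Z_{H'}\cong\AAA$. If $\ell\ne p$ and there are $j$ finite branch points,
  then $e(H)=n(j(1-1/\ell)-1)$, which is at least $n/3$ if it is positive. If
  $\ell=p$, then $e(H)=-1+\sum_{\chi\ne1}(a(\chi)-1)$ with all summands
  nonnegative. The $\chi$ with $a(\chi)\le1$ are those given by
  $\xi^p-\xi=\lambda z$, and they form a subgroup. This yields (b), and also
  $e(H)\ge\max(1,n/2-1)\ge n/4$ if $H$ is not flat.
\end{proof}

\begin{Lemma}\label{L:affine}
  Let $V\trianglelefteq G$ be an elementary abelian $p$-group, and let $A\le G$
  with $e(A)=-1$. Let $W$ be an irreducible $A$-submodule of the character
  group of $V/(V\cap A)$. Then $I\cap AV$ acts on $W$ through a cyclic group of
  order prime to $p$ which is semiregular on $W\setminus\{1\}$.
\end{Lemma}
\begin{proof}
  Let $\chi$ run through representatives of the $A$-orbits of nontrivial
  characters of $V/(V\cap A)$. Let $A_\chi$ be the stabilizer of $\chi$, and
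  set $H_\chi=A_\chi V$ and $H'_\chi=A_\chi\ker\chi$. The character $\chi$
  extends to a character $\tilde\chi$ of $H_\chi$ with kernel $H'_\chi$, and
  $1_A^{AV}=1+\sum_\chi\tilde\chi^{AV}$. The maps $\chi\mapsto\chi^j$, for
  $0<j<p$, permute the orbits. Hence
  \[
  (p-1)(1_A^G-1_{AV}^G)=\sum_\chi(1_{H'_\chi}^G-1_{H_\chi}^G).
  \]
  By the formulas in the proof of Lemma \ref{L:iota}, $\gamma(H)$ and $s(H)$
  depend linearly on $1_H^G$. Both $A$ and $AV$ have $\gamma=0$ and $s=1$. As
  $\gamma$ and $s$ cannot drop in a cover, $H'_\chi$ and $H_\chi$ have the same
  $\gamma$ and the same $s$. So $Z_{H'_\chi}\to Z_{H_\chi}$ is a Galois cover
  of degree $p$ which is ramified at every point at infinity. The Hurwitz
  formula gives $2\gamma-2\ge p(2\gamma-2)+2(p-1)s$, hence $s(H_\chi)=1$. Thus
  $I\cap AV$ and $A$ have the same orbits on $W$.

  The Sylow $p$-subgroup of $I\cap AV$ fixes some $1\ne\chi\in W$. Its fixed
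  points are the characters with orbit length prime to $p$, so they form an
  $A$-submodule, which must be $W$. Hence $I\cap AV$ induces a cyclic group of
  order prime to $p$. The fixed points of its subgroup of index $j$ are the
  characters whose orbit length divides $j$. Again they form an $A$-submodule,
  and the claim follows.
\end{proof}

\begin{Lemma}\label{L:alt}
  Let $H_0\le G$ induce $\Alt_m$ or $\Sym_m$ on a set of $m$ points, where $m$
  is sufficiently large. Let $H_j$ be the pointwise stabilizer of $j$ points.
  Then $\eps(H_3)\gg\abs{H_0}/m^2$.
\end{Lemma}
\begin{proof}
  This is clear unless $H_2$ is flat. A finite separable map $\GGG\to\GGG$ is
  Galois, while $H_2$ is not normal in $H_1$. So $e(H_1)=e(H_0)=-1$. Changing
  $t$ and $\Omega$, we may assume that $G=H_0$ acts faithfully, and we have to
  show $e(H_3)\gg m$. If $\abs I\le m^2$, then $s(H_3)\ge m-3$ and we are done.

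  Note that a primitive group of degree $m$, with a normal Sylow $p$-subgroup
  and cyclic quotient, has order at most $m^2$, and its normal $p$-subgroups
  are trivial or regular. So we may assume that the transitive group $I$ is not
  cyclic, and has $m_1>1$ blocks of size $m_2>1$. Then $s(H_2)=2$ and
  $e(H_2)=0$. Thus $I$ is $2$-transitive on the blocks, and the stabilizer of a
  block is $2$-transitive on that block.

  Let $F(\sigma)$ be the number of fixed points of $\sigma$, and set
  $w(\sigma)=\iota(\sigma)(m-F(\sigma))/\abs G$ for $\sigma\ne1$. Averaging
  Lemma \ref{L:iota} over the conjugates of $H_{j+1}<H_j$, for $j=0,1,2$, gives
  \begin{equation}\label{E:moments}
    \sum w=\sum wF=m-1,\qquad \sum wF(F-1)=e(H_3).
  \end{equation}

  First suppose that a nontrivial element of the inertia group of a finite
  place fixes two points. Let $R$ be the stabilizer of one of them in this
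  inertia group. Let $O_i$ be the orbits of $R$ on the other $m-1$ points, with
  point stabilizers $R_i$, and let $n_{ij}$ be the number of $R_i$-orbits on
  $O_j$. The conjugates of this place contribute to $e(H_3)$ at least
  \[
  \frac1{\abs R}\sum_{\sigma\in R}(m-F(\sigma))(F(\sigma)-1)
  =\sum_{i,j}(\abs{O_j}-n_{ij}).
  \]
  Fix $j$. If $R_j$ is not normal in $R$, then it moves at least half of $O_j$,
  so the term $(j,j)$ is at least $\abs{O_j}/4$. If $R_j$ is normal and does
  not contain some $R_i$, then the term $(i,j)$ is at least $\abs{O_j}/2$.
  Otherwise $R_j\ne1$ properly contains some $R_i$, and the term $(j,i)$ is at
  least $\abs{O_i}/2\ge\abs{O_j}$. No term is used more than twice, so
  $e(H_3)\ge(m-1)/8$.

  Now suppose that there is no such element. Let $w_\infty$ be the part of $w$
  which comes from the places over $\infty$. By \eqref{E:moments} we have
  $\sum w_\infty F\ge\sum w_\infty$. The latter sum equals
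  $\sum_{i\ge1}(m-o_i)/[I:I_i]$, where $o_i$ is the number of orbits of the
  ramification group $I_i$. This is a Swan conductor, hence a positive integer.
  It is at least $m_2$ times the Swan conductor of the action on the blocks. If
  that one vanishes, then $I$ is cyclic on the blocks, so $m_1=2$. In either
  case $\max(m_1,m_2)\sum w_\infty\ge m/2$. Therefore it suffices to prove, for
  each $Q=I_i$ with $i\ge1$, that
  \begin{equation}\label{E:Q}
    \sum_{\sigma\in Q}(m-F)F(F-1)\gg\max(m_1,m_2)\sum_{\sigma\in Q}(m-F)F.
  \end{equation}

  Let $Q_0$ be the kernel of $Q$ on the set of blocks. Elements of $Q\setminus
  Q_0$ fix no block, and $Q_0$ is trivial or regular on each block. So
  $F=m_2\beta$, where $\beta(\sigma)$ is the number of blocks fixed pointwise
  by $\sigma$. This gives \eqref{E:Q} if $m_1\le2m_2$.

  Let $m_1>2m_2$, and let $Q_j$ be the pointwise stabilizer in $Q$ of $j$
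  blocks. Then $[Q_j:Q_{j+1}]\le m_2$, and we may assume $Q_1\ne1$. If $Q_2=1$,
  then $m_1(\abs{Q_1}-1)<\abs{Q_0}\le m_2\abs{Q_1}$, which is false. So
  $Q_2\ne1$. Call two blocks other than the first one equivalent if they give
  the same group $Q_2$ together with the first one. There are at least two
  classes, all of the same size, and $Q_2$ acts nontrivially on each block
  outside its class, apart from the first. So $m_1-\beta$ has average at least
  $(m_1-1)/4$ on $Q_2$. The left hand sum in \eqref{E:Q} is thus at least
  $m_2^3m_1(m_1-1)^2\abs{Q_2}/4$, while the right hand sum is at most
  $m_2^2m_1(m_1-1)\abs{Q_1}$. This proves \eqref{E:Q}.
\end{proof}

Let $\pi(R)$ denote the least index of a proper subgroup of a group $R$. The
next lemma collects what we need from \cite[Theorem D]{LPS} and from
\cite[Theorem 1.1]{LX}, including the description of case (a) of that theorem
and the remark (ii) following it. The bounds on $\pi(R)$ come from
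\cite[Theorem 5.2.2]{KL}.

\begin{Lemma}\label{L:fact}
  Let $S$ be a nonabelian simple group of sufficiently large order, and let
  $S\le AB\le\Aut(S)$ be a group, where $A$ is solvable and $S\not\le B$. Let
  $R$ be the last term of the derived series of $B\cap S$. Up to automorphisms
  of $S$, one of the following holds:
  \begin{itemize}
  \item[(i)] $S=\Alt_m$, and $\Alt_{m-j}\le B\le\Sym_{m-j}\times\Sym_j$ with
    $1\le j\le5$.
  \item[(ii)] $S=\PSL_2(r)$. One of $A\cap S$ and $B\cap S$ lies in a Borel
    subgroup, the other one in a dihedral subgroup of order
    $2(r+1)/\gcd(2,r-1)$.
  \item[(iii)] $S=\PSL_n(r)$ with $n\ge3$, and $A\cap S$ normalizes a Singer
    cycle. Here $R\cong r^{n-1}{:}\mathrm{SL}_{n-1}(r)$ and $\pi(R)\gg
    r^{n-2}$.
  \item[(iv)] $S=\mathrm P\Omega_n(r)$ with $n\ge5$ and Witt index $\lfloor
    n/2\rfloor$, or $S=\mathrm{PSU}_n(r)$ with $n\ge4$ even, and $A\cap S$
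    fixes a maximal totally singular subspace. In the first case $R$ is
    $\Omega^-_{n-1}(r)$ or $\Omega_{n-1}(r)$, and $\pi(R)\gg r^{n-3}$. In the
    second case $R\cong\SU_{n-1}(r)$ and $\pi(R)\gg r^{2n-5}$.
  \end{itemize}
\end{Lemma}

\begin{Definition}
  A \emph{$d$-system} consists of $\Omega/k(t)$, a group $\hat G\supseteq G$ of
  automorphisms of $\Omega$ which fix $t$ and preserve $k$, and a finite
  connected bipartite graph $\Gamma$ of valency at most $d$ on which $\hat G$
  acts. We require that $\hat G$ preserves the two parts and is transitive on
  the edges, that $G$ is faithful on the vertices, and that $e(G_v)=-1$ for all
  vertex stabilizers $G_v$.

  We fix an edge $xy$. A \emph{patch} is a connected set $D$ of vertices which
  contains $x$ and $y$. For $H\le G$, its pointwise stabilizer in $H$ is $H_D$.
  We write $H_{xy}=H_x\cap H_y$ and $E=G_{xy}$. A subgroup of $G$ is
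  \emph{invariant} if it is normal in $\hat G$. The \emph{closure} of an
  invariant subgroup $N$ is the group of elements of $G$ which fix every
  $N$-orbit of vertices.
\end{Definition}

Note that $G=IG_v$ for each vertex $v$, and that $\hat G$ preserves $e$ and
$\iota$.

\begin{Lemma}\label{L:upper}
  Every patch satisfies $\eps(G_D)\le2\abs D\,[G_y:E]\,\abs{G_x}$. The same
  holds with $x$ and $y$ interchanged.
\end{Lemma}
\begin{proof}
  Set $a=[G_x:E]$ and $b=[G_y:E]$. The field $\Omega^E$ is the compositum of
  two rational subfields of indices $a$ and $b$. So $\gamma(E)\le(a-1)(b-1)$ by
  Riemann's inequality, and $s(E)\le\min(a,b)$. Hence
  $\iota(G_x\setminus E)=\abs E(e(E)+a)\le2ab\abs E$, and likewise for $y$.
  By edge-transitivity, $\iota(G_v\setminus G_w)\le2ab\abs E$ for all adjacent
  $v,w$. An element of $G_x\setminus G_D$ fixes the inner end and moves the
  outer end of some edge of a spanning tree of $D$ rooted at $x$. Thus
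  $\eps(G_D)\le\iota(G_x\setminus G_D)\le2\abs Dab\abs E$.
\end{proof}

Suppose that a subgroup of $G$, or a finite set of points, $\varphi(v)$ is
attached to each vertex $v$, compatibly with the action of $\hat G$. Define
$\varphi(D)$ for all sets $D$ of vertices by one of three rules: the
intersection, the union, or the group generated by the $\varphi(v)$ with $v\in
D$. Let $\Gamma_i$ be the set of vertices at distance at most $i$ from
$\{x,y\}$.

\begin{Lemma}\label{L:greedy}
  \begin{itemize}
  \item[(a)] The sequence $\varphi(\Gamma_0),\varphi(\Gamma_1),\dots$ is
    strictly monotone until it reaches $\varphi(\Gamma)$.
  \item[(b)] For each $j$ there is a patch with $\abs D\le j^2+2$ such that
    either $\varphi(D)=\varphi(\Gamma)$, or $\varphi(\Gamma_0)$ and
    $\varphi(D)$ are joined by a strict chain of length $j$ of subgroups or
    sets.
  \end{itemize}
\end{Lemma}
\begin{proof}
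  (a) Suppose that $\varphi(\Gamma_i)=\varphi(\Gamma_{i+1})$. The ball of
  radius $i$ around an edge adjacent to $xy$ lies in $\Gamma_{i+1}$. Its value
  under $\varphi$ is comparable with $\varphi(\Gamma_i)$ and has the same size,
  so the two are equal. By edge-transitivity and connectedness, all balls of
  radius $i$ around edges have the same value, which is then $\varphi(\Gamma)$.

  (b) Successively add vertices of $\Gamma_j$ which change the value of
  $\varphi$. Stop after $j$ steps or on reaching $\varphi(\Gamma_j)$, and join
  these vertices to $\{x,y\}$ by shortest paths. Now use (a).
\end{proof}

We come to the lower bound which is to be compared with Lemma \ref{L:upper}.
Given an invariant subgroup $M$, let $J$ be the largest length of an $M$-orbit
of vertices. We write $A\preceq B$ if $A\le c(1+\log(dJ))^cB$ for an absolute
constant $c$.

\begin{Proposition}\label{P:lower}
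  Consider a $d$-system in which the trivial group is not flat, but the closure
  of every nontrivial invariant subgroup is flat. Then there are an invariant
  subgroup $M\ne1$ and a patch $D$ with
  \[
  \abs D\preceq1,\qquad \eps(G_D)\succeq\max(\abs{G_xM},\abs{G_yM})/d^2.
  \]
\end{Proposition}

\begin{proof}[Proof if $G$ has a nontrivial abelian normal subgroup]
  Among the abelian minimal invariant subgroups choose $V$ whose closure $N$
  has least order. Then $V$ is an elementary abelian $\ell$-group, and $N$ is
  flat. For each vertex $v$ we have $N=VN_v$, so $N$ acts on the orbit
  $v^V\cong V/V_v$ by affine maps, with $v$ as origin. We take $M=V$. Since
  $[G_x:E]$ and $[G_y:E]$ are at most $d$, it is enough to achieve
  \begin{equation}\label{E:goal}
    \abs D\preceq1,\qquad\eps(G_D)\gg\abs{EV}/d.
  \end{equation}

  The centralizer $N'$ of $V$ in $N$ induces the same group as $V$ on each
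  $V$-orbit. So $N'$ is an elementary abelian $\ell$-group. We claim that the
  image of $I\cap N$ in $N/N'$ is cyclic of order $n$ prime to $p$, with
  \begin{equation}\label{E:n}
    n\le2d\,[N:N_{xy}V].
  \end{equation}
  To see this we may assume that $V$ moves $x$. Then the $\hat G$-conjugates of
  $V_x$ intersect trivially.

  Let $\ell\ne p$. The group $I\cap G_xV$ is transitive on $x^V$, whose size is
  a power $\ell^j$. So its Sylow $p$-subgroup acts trivially there, and it
  induces a regular cyclic group. An element of order $\ell^j$ exists in
  $\mathrm{AGL}_j(\ell)$ only if $j=1$ or $\ell^j=4$, and its linear part has
  order at most $2$. The same applies to all conjugates of $x$, so $n\le2$.

  Let $\ell=p$, and choose $W$ as in Lemma \ref{L:affine} with $A=G_x$. The
  order of the group induced on $W$ by $I\cap N$ does not depend on $I$,
  because all choices of $I$ are conjugate under $G_x$. The character group of
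  $V$ is the sum of the $\hat G$-conjugates of $W$. So $I\cap N$ induces on $V$
  a cyclic group of order $n$ prime to $p$, which is semiregular on the nonzero
  elements of each $V/V_v$. A power of a generator, with exponent at most
  $[N:N_{xy}V]$, is induced by some $\tau\in N_{xy}$. If $N_x=N_y$, then all
  $N_v$ are equal, hence trivial, and $n=1$. Otherwise let, say, $N_x\not\le
  N_y$. Then the $N_x$-orbit of $y$ is a $\tau$-invariant subset of $y^V$ with
  at least $2$ and at most $d$ elements. So $\tau$ has order less than $d$ on
  $V$, and \eqref{E:n} follows.

  The group $\bar G=G/N$ acts faithfully on $Z=Z_N$, and its subgroups $\bar
  G_v=G_vN/N$ intersect trivially. If $Z\cong\AAA$, let $T$ be the group of
  translations in $\bar G$.

  \medskip\noindent\emph{Case 1: $Z\cong\AAA$ and $\abs T\ge8$.} Let $P$ be the
  preimage of $T$ in $G$, and set $T_v=T\cap\bar G_v$. We first show that
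  $[E:P_{xy}]\le d$, and that $G_{D_0}\le P$ for a patch $D_0$ with at most
  three vertices.

  If $T_x=T_y$, then all $T_v$ are trivial and all $\bar G_v$ are cyclic. The
  groups $\bar G_v\cap\bar G_w$ then coincide for all edges $vw$, so they are
  trivial and $E\le N$. Otherwise let, say, $\tau\in T_x\setminus T_y$. The
  leading coefficients of the elements of $\bar G_x\cap\bar G_y$ generate a
  finite field over which $T_x$ and $T_y$ are vector spaces. As $[T_x:T_x\cap
  T_y]\le d$, this field has at most $d$ elements, so $[E:P_{xy}]\le d$. Let
  $y'$ be the image of $y$ under an element of $G_x$ which induces $\tau$. If
  an element fixing $x,y,y'$ had leading coefficient $\lambda\ne1$, then its
  commutator with $\tau$ would give $(\lambda-1)\tau\in T_y$, hence $\tau\in
  T_y$. So $D_0=\{x,y,y'\}$ will do.

  Suppose that the cover $Z_1\to Z$ of affine curves is ramified. Let
  $\Sigma_v\subset Z$ be the branch locus of $Z_{N_v}\to Z$. The union of all
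  $\Sigma_v$ is nonempty and $T$-invariant, and $\Sigma_x\cup\Sigma_y$ is a
  nonempty union of orbits of $T_x\cap T_y$. Set $\mu=\max(8,\abs{T_x\cap
  T_y})$. Lemma \ref{L:greedy} gives a patch $D\supseteq D_0$ of bounded size
  with
  \[
  \Bigl\lvert\bigcup_{v\in D}\Sigma_v\Bigr\rvert\ge\mu,\qquad
  \Bigl\lvert\bigcap_{v\in D}T_v\Bigr\rvert\le\mu/8.
  \]
  An inertia group in $N$ over a point $z\in\Sigma_v$ fixes at most half of the
  affine space $v^V$. So for at least half of the places over $z$, at least
  half of the inertia group lies outside $N_v$. Thus each such $z$ contributes
  at least $\abs N/4$ to $\iota(N\setminus N_D)$. Lemma \ref{L:iota} yields
  \[
  \eps(G_D)\ge-\abs{G_DN}+\mu\abs N/4\ge\mu\abs N/8\ge\abs{EV}/(8d).
  \]

  Now suppose that $Z_1\to Z$ is unramified. The affine line has no tame
  unramified covers, so $N$ is generated by the wild inertia groups at
  infinity. For $\ell\ne p$ we saw that these act trivially on the $V$-orbits
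  of a vertex moved by $V$. So $\ell=p$, and $N=N'$ by the claim above. Hence
  $P$ is a $p$-group, and $V$ is central in $P$ by minimality. For each $v$,
  the map $Z_{P_v}\to Z_{P_vV}=Z/T_v\cong\AAA$ is an unramified Galois cover
  with group $V/V_v$, so $s(P_v)=1$.

  If $P_x$ or $P_y$ is not flat, then Lemma \ref{L:abelian}(a) gives
  $\eps(G_{D_0})\ge\abs{P_{xy}V}/4\ge\abs{EV}/(4d)$. Otherwise
  $Z_{P_v}\cong\AAA$ for all $v$. Then $Z_{P_v}\to Z/T_v\to Z_P$ is composed of
  quotients by translation groups. So it is given by an additive polynomial
  plus a constant, and is Galois with elementary abelian group. The $P_v$
  intersect trivially, so $e(1)=-1$ by Lemma \ref{L:abelian}(b), contrary to
  the hypothesis.

  \medskip\noindent\emph{Case 2: $Z\cong\GGG$ or $\abs T<8$.} Here $\bar G$ has
  a cyclic subgroup of bounded index which is normalized by $\hat G$. Its
  intersection with $\bar G_x\cap\bar G_y$ is normalized by $\hat G$ too, hence
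  is trivial. So $\bar G_x\cap\bar G_y$ has bounded order. Therefore
  $\abs{EV}\ll\abs{N_{xy}V}$, and Lemma \ref{L:greedy} gives a patch $D_0$ of
  bounded size with $G_{D_0}\le N$. In view of \eqref{E:n}, it is enough to
  achieve $\eps(G_D)\gg\abs N/n$.

  Let $H(v)$ be the kernel of $N$ on $V/V_v$. We claim that each vertex $v$
  lies in a connected set $D(v)$ with $\abs{D(v)}\preceq1$ and $N_{D(v)}\le
  H(v)$. We may assume $v\in\{x,y\}$. If all $N'_w$ are trivial, then $N'=V$
  has order at most $J$, and $N_x$ embeds in $\GL(V)$. So
  $\log\abs{N_x}\preceq1$, and Lemma \ref{L:greedy} gives $N_{D(v)}=1$.
  Otherwise the $N'_w$ generate a nontrivial abelian invariant subgroup $U$. By
  the choice of $V$, it has the same orbits as $V$. As $[U:N'_v]\le J$, Lemma
  \ref{L:greedy}(a) shows that $U$ is generated by $N'_v$ and at most $\log_2J$
  elements, each of which fixes a vertex of $\Gamma_i$ with $i\le\log_2J$. The
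  images of $v$ under these elements span $v^V$, and have distance at most
  $2i+2$ from $v$. Joining them to $v$ gives $D(v)$.

  The $H(v)$ intersect in $N'$. By Lemma \ref{L:greedy} there is a patch $D_1$
  with $\abs{D_1}\preceq1$ such that $H=\bigcap_{v\in D_1}H(v)$ equals $N'$ or
  has index greater than $2n$ in $N$. Let $D$ be the union of $D_0$, $D_1$ and
  the $D(v)$ with $v\in D_1$. Then $G_D\le H$, and $s(H)\ge[N:H]/n$. If $H$ is
  not flat, we get $\eps(G_D)\ge\abs N/(3n)$.

  So let $H$ be flat. Then $H=N'$ and $[N:N']\le2n$. We cannot have both
  $\ell=p$ and $e(N'_x)=e(N'_y)=-1$, since Lemma \ref{L:abelian}(b) would give
  $e(1)=-1$. Hence if $H'\le N'_{xy}$ is flat, then $Z_{H'}\cong\GGG$ or
  $\ell\ne p$. As $N'/H'$ acts faithfully on $Z_{H'}$, it has order at most
  $\ell^2$. Lemma \ref{L:greedy} with $j=3$ therefore gives a patch $D_2$ of
  bounded size such that $N'_{D_2}$ is not flat. By Lemma \ref{L:abelian}(a),
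  $\eps(G_{D\cup D_2})\ge\abs{N'}/4\ge\abs N/(8n)$. This proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof if $G$ has no nontrivial abelian normal subgroup]
  The group $M$ will be an invariant product of simple factors of the socle of
  $G$. We start with three observations.

  First, at most $2\log_2J$ factors of $M$ move a given vertex $v$. Indeed, a
  product of at most $\log_2J$ of them is transitive on $v^M$. The product of
  the others centralizes it, so is semiregular on $v^M$ and has order at most
  $J$. Also, $\pi(S)\le J$ for every factor $S$.

  Second, it suffices to find a factor $S$ which moves $x$ or $y$, and a patch
  with $\abs D\preceq1$, such that
  \begin{equation}\label{E:goal2}
    \eps(G_D)\succeq\abs{G_vM}/\delta^2,\qquad\delta=\min(d,\pi(S)),
  \end{equation}
  for each $v\in\{x,y\}$ moved by $S$. For if $S$ fixes the other end $w$, then
  $\pi(S)\le[M_w:M_{xy}]\le d$, and so $\abs{G_wM}\le d\abs{EM}/\pi(S)\le
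  d\abs{G_vM}/\delta$.

  Third, fix a factor $S$. Let $\bar I$ and $A_v$ be the images in $\Aut(S)$ of
  the normalizers of $S$ in $I$ and in $G_v$, and set $B_v=A_v\cap S$. Then
  \begin{equation}\label{E:fact}
    \bar IS=\bar I\,(A_v\cap\bar IS)\quad\text{for every vertex }v.
  \end{equation}
  To see this, let $S_i$ be the $G_v$-conjugates of $S$, and $B_i\le S_i$ the
  corresponding conjugates of $B_v$. The projection of $M_v$ to $S_i$ lies in
  $B_i$. So $G_vM$ acts in product action on $\prod_iB_i\backslash S_i$, with
  $G_v$ fixing a point, and $I\cap G_vM$ is transitive. The normalizer of $S$
  in $I\cap G_vM$ is then transitive on $B_v\backslash S$. Otherwise the
  translates of a proper invariant subset would define a proper invariant
  subset of the product. Thus $S\subseteq A_v\bar I$, which gives
  \eqref{E:fact}.

  \medskip\noindent\emph{Case 1: The socle has a factor $\Alt_m$, with $m$
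  larger than a suitable absolute constant.} Let $M$ be the product of its
  $\hat G$-conjugates $S_i$, and let $\Delta_i$ be the natural $S_i$-set. Then
  $\hat G$ acts on the disjoint union of the $\Delta_i$. Fix a vertex $v$, and
  let $B_i$ be the group $B_v$ formed with $S_i$. Let $\Delta(v)$ be the union,
  over all $i$, of the $B_i$-orbits on $\Delta_i$ of length at most $5$. By
  \eqref{E:fact} and Lemma \ref{L:fact}, we have
  $\abs{\Delta_i\cap\Delta(v)}\le5$, and $B_i$ contains
  $R_i=\Alt(\Delta_i\setminus\Delta(v))$ with index at most $120$.

  We claim that $R_i\le M_v$ for all $i$. Let $\Sigma$ be the set of indices
  for which this fails, set $j=\abs\Sigma$, and let $\bar M$ be the projection
  of $M_v$ to $\Pi=\prod_{i\in\Sigma}S_i$. Then $\bar M$ contains no $R_i$ with
  $i\in\Sigma$. This follows from Goursat's lemma, as $M_v$ contains the
  remaining $R_{i'}$ and $[B_{i'}:R_{i'}]\le120$. The projection of $\bar
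  M\cap\prod_{i\in\Sigma}R_i$ to $R_i$ is normalized by $B_i$, so is $1$ or
  $R_i$. A subdirect product of nonabelian simple groups is a direct product of
  diagonal subgroups, and here each of these involves at least two factors.
  Therefore $[\Pi:\bar M]\ge(\sqrt{m!}/240)^j$.

  On the other hand, $I\cap G_vM$ induces a solvable transitive group on the
  cosets of $\bar M$ in $\Pi$. Its subgroup centralizing $\Pi$ is a section of
  $\Pi$, and the quotient embeds in $\Aut(\Pi)\le\Sym_{mj}$. Solvable
  subgroups, and hence solvable sections, of $\Sym_{mj}$ have order at most
  $3^{mj}$ by \cite{Di}. So $[\Pi:\bar M]\le9^{mj}$. As $m$ is large, $j=0$.

  Since $M\ne1$, some $\Delta(v)$ is nonempty, and then it is not
  $M$-invariant. So $\Delta(x)\ne\Delta(y)$. Let, say, $\alpha\in\Delta_i$ lie
  in $\Delta(y)\setminus\Delta(x)$. For each $\beta\in\Delta_i$ outside
  $\Delta(x)\cup\Delta(y)$, a suitable $3$-cycle in $M_x$ sends $y$ to a
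  neighbor $y_\beta$ of $x$ with $\Delta(y_\beta)\setminus\Delta(y)=\{\beta\}$.
  In particular $d\ge m-10$. Let $D$ consist of $x$, $y$ and three of the
  $y_\beta$. Then $G_D$ fixes three points of $\Delta_i$. If $S=S_i$ moves
  $v\in\{x,y\}$, then the normalizer of $S$ in $G_vM$ has index at most
  $2\log_2J$. Lemma \ref{L:alt}, applied to this normalizer, gives
  \eqref{E:goal2}.

  \medskip\noindent\emph{Case 2: There is no such factor.} Let $M$ be the
  socle. Each factor $S$ has bounded order or is of Lie type. Hence
  $\log\abs{\Aut(S)}\ll(\log\pi(S))^2\preceq1$ and
  $\abs{\Out(S)}\ll\log\abs S\preceq1$.

  We first find a factor $S$ moving $x$ or $y$, and a patch with $\abs
  D\preceq1$, such that $G_D$ centralizes $S$. If no factor fixes a vertex,
  then $M$ has at most $2\log_2J$ factors. As $G$ embeds in $\Aut(M)$, we get
  $\log\abs G\preceq1$, and Lemma \ref{L:greedy} gives $G_D=1$.

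  Otherwise, by connectedness, some factor $S$ fixes one end $w$ of the edge
  $xy$ and moves the other end $v$. The orbit $v^S$ consists of neighbors of
  $w$. If $\sigma\in G$ fixes $v^S$ pointwise, then each $\tau\in S$ induces
  the same permutation of $v^S$ as $\tau^\sigma$. So $S^\sigma$ does not
  commute with $S$, hence $S^\sigma=S$, and $\sigma$ centralizes $S$.
  Conversely, the centralizer of $S$ in $E$ fixes $v^S$ pointwise, and has
  index at most $2\abs{\Aut(S)}\log_2J$ in $E$. So at most $\log_2$ of this
  index many points of $v^S$, together with $x$ and $y$, form the required
  patch.

  Let $v\in\{x,y\}$ be moved by $S$, and let $C$ be the centralizer of $S$ in
  $G_vM$. Then $G_D\le C$ and $[G_vM:C\times S]\preceq1$. As $S$ is not
  solvable, $C$ is not flat. This gives \eqref{E:goal2} if $\abs S$ is bounded.
  For large $S$ it suffices to find $H\le S$ such that
  \begin{equation}\label{E:goal3}
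    \bar I\cap S\text{ has }j\ge3\text{ orbits on }S/H,\qquad
    [S:H]/j\preceq\delta^2.
  \end{equation}
  Indeed, then $s(C\times H)\ge j$, so $\eps(G_D)\ge\abs C\abs Hj/3$.

  From now on $v$ is an arbitrary vertex. The group $G_v$ has a subnormal
  series whose factors embed in $\Sym_d$. So if $B_v=S$ for some $v$, then $S$
  is a section of $\Sym_d$, which implies $\pi(S)\le d$. Note also that
  $[B_v:B_v\cap B_w]\le d$ for adjacent $v,w$, and that $S$ permutes the groups
  $B_v$ by conjugation.

  Suppose that $\bar IS$ has no factorization $\bar IB$ with $S\not\le B$. Then
  $B_v=S$ by \eqref{E:fact}, so $\delta=\pi(S)$. Moreover $\bar I\cap S$ is
  intransitive on a primitive $S$-set of size $\pi(S)$. A nontrivial orbital
  digraph of this set is strongly connected and not bipartite. Therefore $\bar
  I\cap S$ has at least three orbits on its arcs, and the stabilizer $H$ of an
  arc satisfies \eqref{E:goal3}.

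  Otherwise Lemma \ref{L:fact} applies with $A=\bar I$. Let $S=\PSL_2(r)$. Then
  $\abs{\bar I\cap S}\le r^2$, so $H=1$ will do once we know $\delta\succeq r$.
  We may assume $d<\pi(S)$, so all $B_v$ are proper. By \eqref{E:fact},
  $\abs S\le\abs{\bar I\cap S}\abs{B_v}\abs{\Out(S)}$. So $B_v$ has index at
  most $2\abs{\Out(S)}$ in a Borel or dihedral group $B_v^*$ as in Lemma
  \ref{L:fact}(ii). The $B_v$ generate $S$, so $B_v^*\ne B_w^*$ for some edge
  $vw$. Then $[B_v^*:B_v^*\cap B_w^*]\gg r$, hence $d\succeq r$.

  In the cases (iii) and (iv), choose the factorization $\bar IB$ with $\pi(R)$
  minimal. Clearly $\pi(S)\ge\pi(R)$. Suppose that $d<\pi(R)$. Then all $B_v$
  are proper, and the last term $R_v\ne1$ of the derived series of $B_v$ has no
  proper subgroup of index at most $d$. So $R_v\le B_w$, hence $R_v\le R_w$,
  for adjacent $v,w$. Thus all $R_v$ coincide and are normal in $S$, which is
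  absurd. So $\delta\ge\pi(R)$.

  In case (iii) we have $\abs{\bar I\cap S}\le2nr^{n-1}\preceq\pi(R)^2$, and we
  take $H=1$. In case (iv) let $H$ be the stabilizer of a totally singular
  $2$-space. There are $\ll r^{2n-7}$ such spaces in the orthogonal case and
  $\ll r^{4n-12}$ in the unitary case, so $[S:H]\ll\pi(R)^2$. They meet the
  maximal totally singular subspace fixed by $\bar I\cap S$ in dimension $0$,
  $1$ or $2$, and all three values occur. This gives \eqref{E:goal3}.
\end{proof}

\section{Proof of the Theorems}
\subsection{Proof of Theorem \ref{T:main}}
Both variables occur in $q$. Let $x$ be transcendental over $K$, and let
$q(x,y)=0$. By L\"uroth's theorem and \cite[Lemma 2.7(a)]{KMS}, the field
$K(x)\cap K(y)$ has a generator $t$ which is a polynomial in $x$ and a
polynomial in $y$, and $f(x)=g(y)=\Phi(t)$ for a polynomial $\Phi$. So we may
assume $t=f(x)=g(y)$. We prove the slightly stronger bounds
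\begin{equation}\label{E:strong}
  \deg u\le c(\deg_Xq)\,d^2(1+\log d)^c,\qquad
  \deg v\le c(\deg_Yq)\,d^2(1+\log d)^c.
\end{equation}

We first remove inseparability. If $p>0$, write $q=\tilde q(X^i,Y^j)$ with $i$
and $j$ maximal powers of $p$. The ring $K[x,y]$ is free over $K[x^i,y^j]$,
with basis $x^\alpha y^\beta$ for $0\le\alpha<i$ and $0\le\beta<j$. So
$f(x)=g(y)$ forces $f\in K[X^i]$ and $g\in K[X^j]$. The bounds
\eqref{E:strong} for $\tilde q$ imply those for $q$. Thus we may assume that
$K(x,y)$ is separable over both $K(x)$ and $K(y)$.

If now one of $f$ and $g$ lies in $K[X^p]$, then so does the other one, and
$f(X)-g(Y)=(f_0(X)-g_0(Y))^p$ with $f_0,g_0\in\bar K[X]$. As $q$ is squarefree
over $\bar K$, it divides $f_0(X)-g_0(Y)$. Apply to the coefficients a
$K$-linear form $\bar K\to K$ which does not vanish on the leading coefficient
of $f_0$. We get a nonconstant element of $K(x)\cap K(y)$ whose degree in $x$
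is less than $\deg f$, a contradiction. So $K(x,y)/K(t)$ is separable.

Set $k=\bar K$. Let $\Omega$ be the splitting field of $f(X)-t$ and $g(X)-t$
over $k(t)$, and let $\hat G=\Aut(\Omega/K(t))$. The two parts of $\Gamma$ are
the sets of roots of these two polynomials, with $x'$ adjacent to $y'$ if
$q(x',y')=0$. As $q$ is irreducible, $\hat G$ is transitive on the edges. As
$K(x)\cap K(y)=K(t)$, the stabilizers of $x$ and $y$ generate the group induced
by $\hat G$, so $\Gamma$ is connected. Thus we have a $d$-system.

We claim that there is a flat invariant subgroup $N$ whose orbit lengths
$\abs{x^N}$ and $\abs{y^N}$ obey the bounds \eqref{E:strong}. If the trivial
group is flat, take $N=1$. Otherwise let $N_0$ be maximal among the invariant
subgroups which are not flat and equal their closure. The field $\Omega^{N_0}$
and the graph of $N_0$-orbits form a $d$-system to which Proposition
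\ref{P:lower} applies. It gives a group $M/N_0$ and a patch. Lifting a spanning
tree of this patch, we get a patch $D$ of the same size in $\Gamma$. Then
$G_D$ lies in the preimage of the stabilizer of the original patch. By Lemmas
\ref{L:iota} and \ref{L:upper},
\[
\abs{G_xM}/d^2\preceq\eps(G_D)\le2\abs D(\deg_Xq)\abs{G_x}.
\]
So $\abs{x^M}\preceq(\deg_Xq)d^2$, and likewise
$\abs{y^M}\preceq(\deg_Yq)d^2$. The number $J$ implicit in $\preceq$ is at most
$\max(\abs{x^M},\abs{y^M})$. Hence $J\preceq d^3$, which implies $\log
J\ll1+\log d$. The closure $N$ of $M$ is flat and has the same orbits as $M$,
so the claim holds.

The orbit $x^N$ is a block for $\hat G$, so it corresponds to a field between
$K(t)$ and $K(x)$. As above, this field is $K(u(x))$ with $f=f_1\circ u$,
where $f_1,u\in K[X]$ and $\deg u=\abs{x^N}$. Similarly $g=g_1\circ v$ with
$\deg v=\abs{y^N}$. The elements $t$, $u(x)$ and $v(y)$ are coordinates on the
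quotients of $Z_N$ by $\bar G=G/N$, $\bar G_x=G_xN/N$ and $\bar G_y=G_yN/N$.

Suppose that $Z_N\cong\GGG$. Each of the three groups interchanges the two
points at infinity. Choose the coordinate $z$ such that $\bar G_x$ contains
$z\mapsto1/z$. Then $\bar G$ is generated by this map and by $z\mapsto\zeta z$,
where $\zeta$ has order $h$ prime to $p$. The group $\bar G_y$ contains a map
$z\mapsto\xi^2/z$ with $\xi^{2h}=1$. Up to linear changes,
\[
t=z^h+z^{-h},\qquad u(x)=z^r+z^{-r},\qquad v(y)=(z/\xi)^s+(\xi/z)^s,
\]
where $r$ and $s$ divide $h$. This is case (a), with $n=h/r$, $m=h/s$ and sign
$\xi^h$.

Suppose that $Z_N\cong\AAA$. For a suitable coordinate $z$, the group $\bar G$
is generated by a translation group $T$ and by $z\mapsto\zeta z$, where $\zeta$
has order $h$ prime to $p$. Let $L_T(z)=\prod_{\tau\in T}(z-\tau)$. Up to a
linear change, $t=L_T(z)^h$. A conjugate of $\bar G_x$ is generated by a
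subgroup $T'\le T$ and by $z\mapsto\zeta^{h/r}z$, for a divisor $r$ of $h$. So
a conjugate of $u(x)$ equals $L_{T'}(z)^r$, up to a linear change. We have
$L_T=L_1\circ L_{T'}$ with $L_1$ separable and additive, hence
$f_2(X^r)=L_1(X)^h$. The same argument applies to $g_1$, and we obtain case
(b). \qed

\subsection{Proof of Theorem \ref{T:sharp}}
Set $k=\bar K$, and let $\Omega=k(x,z)$ with $x^{r+1}+z^{r+1}=1$. The unitary
group $U=\mathrm{GU}_2(r)$, of order $(r+1)(r^3-r)$, acts linearly on $x$ and
$z$. An element of $U$ multiplies $xz^{r^2}-x^{r^2}z$ by its determinant, whose
order divides $r+1$. So $U$ fixes
\[
t=(xz^{r^2}-x^{r^2}z)^{r+1}
=x^{r+1}z^{r+1}\bigl((1-x^{r+1})^{r-1}-x^{r^2-1}\bigr)^{r+1}=f(x).
\]
As $\deg f=r^3-r$, we get $\Omega^U=k(t)$. The element $y=ax+bz$ is conjugate
to $x$ under $U$, so $f(y)=t$. We have $q(x,y)=0$, and $q$ is irreducible
because it arises from the smooth curve $X^{r+1}+Y^{r+1}=1$ by a linear
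substitution. So $q$ divides $f(X)-f(Y)$.

The stabilizers $A$ of $x$ and $B$ of $y$ map onto cyclic subgroups of order
$r+1$ of $\mathrm{PGU}_2(r)\cong\mathrm{PGL}_2(r)$. These are distinct, since
$ab\ne0$. By Dickson's list of subgroups they generate $\mathrm{PGL}_2(r)$. So
$\langle A,B\rangle$ contains the commutator subgroup $\SU_2(r)$ of $U$. Also
$U=A\SU_2(r)$, hence $\langle A,B\rangle=U$.

Now consider a decomposition as in the theorem. The element
$f_1(u(x))=g_1(v(y))$ is fixed by $A$ and $B$, so $\Phi$ is linear. In both
cases (a) and (b), the polynomial $f_1$ has solvable monodromy group. So the
perfect group $\SU_2(r)$ fixes $u(x)$, and so does $A$. Thus $u(x)\in k(t)$,
and $\deg u=r^3-r=d(d-1)(d-2)$. The same holds for $v$. \qed

\begin{Remark}
  By Theorems \ref{T:main} and \ref{T:sharp}, and Bertrand's postulate, the
  least bound for $\deg u$ and $\deg v$ which holds for all fields and all
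  factors of degree at most $d$ is $d^{3+o(1)}$. We do not know whether the
  logarithmic factor in Theorem \ref{T:main} can be omitted.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{BKN} A.~Behajaina, J.~K\"onig, D.~Neftin, \emph{The
  Davenport--Lewis--Schinzel problem on the reducibility of $f(X)-g(Y)$},
  arXiv:2603.27728 (2026).
\bibitem{Bilu} Yu.~F.~Bilu, \emph{Quadratic factors of $f(x)-g(y)$}, Acta
  Arith.\ 90 (1999), 341--355.
\bibitem{Di} J.~D.~Dixon, \emph{The Fitting subgroup of a linear solvable
  group}, J.\ Austral.\ Math.\ Soc.\ 7 (1967), 417--424.
\bibitem{GM} R.~M.~Guralnick, P.~M\"uller, \emph{Exceptional polynomials of
  affine type}, J.\ Algebra 194 (1997), 429--454.
\bibitem{GS} R.~M.~Guralnick, J.~Saxl, \emph{Monodromy groups of polynomials},
  in: Groups of Lie Type and their Geometries, Cambridge Univ.\ Press, 1995.
\bibitem{GZ} R.~M.~Guralnick, M.~E.~Zieve, \emph{Polynomials with
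  $\mathrm{PSL}(2)$ monodromy}, Ann.\ of Math.\ 172 (2010); arXiv:0707.1835.
\bibitem{Ho} M.~Homma, \emph{Galois points for a Hermitian curve}, Comm.\
  Algebra 34 (2006).
\bibitem{KL} P.~Kleidman, M.~W.~Liebeck, \emph{The Subgroup Structure of the
  Finite Classical Groups}, Cambridge Univ.\ Press, 1990.
\bibitem{Kr} R.~Krishnamoorthy, \emph{Correspondences without a core}, Algebra
  Number Theory 12 (2018); arXiv:1704.00335.
\bibitem{KMS} M.~Kulkarni, P.~M\"uller, B.~Sury, \emph{Quadratic factors of
  $f(X)-g(Y)$}, Indag.\ Math.\ 18 (2007). We follow the numbering of the 2006
  arXiv version.
\bibitem{LX} C.~H.~Li, B.~Xia, \emph{Factorizations of almost simple groups
  with a solvable factor, and Cayley graphs of solvable groups}, Mem.\ Amer.\
  Math.\ Soc.\ 279 (2022); arXiv:1408.0350.
\bibitem{LPS} M.~W.~Liebeck, C.~E.~Praeger, J.~Saxl, \emph{The maximal
  factorizations of the finite simple groups and their automorphism groups},
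  Mem.\ Amer.\ Math.\ Soc.\ 86 (1990), no.~432.
\bibitem{Pa} F.~Pakovich, \emph{Tame rational functions: decompositions of
  iterates and orbit intersections}, J.\ Eur.\ Math.\ Soc.\ 25 (2023).
\bibitem{Pr} C.~E.~Praeger, \emph{An O'Nan--Scott theorem for finite
  quasiprimitive permutation groups and an application to $2$-arc transitive
  graphs}, J.\ London Math.\ Soc.\ 47 (1993), 227--239.
\end{thebibliography}
\end{document}
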